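\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title{Almost fixed points in Banach spaces not containing $\ell^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\NORM}[1]{\Big\lVert#1\Big\rVert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\inv}{^{-1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\begin{abstract}
We construct an infinite $2$-generated group for which every affine isometric action on a reflexive Banach space, and more generally on a Banach space not containing $\ell^1$, has almost fixed points. Every countable group embeds into such a group, and the exclusion of $\ell^1$ is necessary. The construction uses a metric substitute for the finite conjugacy classes in Rosendal's vanishing theorem \cite{rosendal}. For finitely generated non-amenable groups, we show that this substitute is equivalent to the vanishing of reduced $1$-cohomology with mixing reflexive coefficients.
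\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper asks how far the rigidity of a group can extend beyond uniformly convex Banach spaces. All Banach spaces are real. An {\em isometric Banach $G$-module} $(X,\pi)$ is a Banach space on which the group $G$ acts by linear isometries. The affine actions with linear part $\pi$ are those of the form
$$
\alpha(g)x=\pi(g)x+\phi(g),
$$
where $\phi$ is a {\em cocycle}, that is, $\phi(gf)=\pi(g)\phi(f)+\phi(g)$. When $G$ is countable, $\alpha$ {\em almost fixes a point} if there are $x_n\in X$ with $\norm{\alpha(g)x_n-x_n}\to 0$ for every $g\in G$. The cohomology $H^1(G,X)$ vanishes exactly when all these actions fix a point, and the reduced cohomology $\ov H^1(G,X)$ vanishes exactly when they all almost fix a point.

For Hilbert modules and finitely generated $G$, the vanishing of all $H^1$ and of all $\ov H^1$ are both equivalent to property (T), by a theorem of Y. Shalom \cite{shalom}. Following the work of U. Bader, A. Furman, T. Gelander and N. Monod \cite{BFGM}, fixed point theorems have been found for much larger classes of spaces. Higher rank lattices have fixed points on super-reflexive spaces by I. Oppenheim \cite{oppenheim} and T. de Laat and M. de la Salle \cite{dLdlS}. So do M. Gromov's random groups \cite{gromov}, by A. Naor and L. Silberman \cite{NS}. For lattices in ${\rm SL}_3(\Q_p)$, V. Lafforgue \cite{lafforgue} reached all spaces of non-trivial type.

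There is no such theorem for reflexive spaces, since N. Brown and E. Guentner \cite{BG} showed that every countable group acts properly on one. Their result leaves room for a theorem on almost fixed points. However, the vanishing theorems for reduced cohomology in this generality require commutation or controlled F\o lner sets. We refer to U. Bader, C. Rosendal and R. Sauer \cite{BRS}, Y. Cornulier and R. Tessera \cite{CT} and C. Rosendal \cite{rosendal}; see also A. Thom \cite{thom} for the super-reflexive case. For instance, it is shown in \cite{rosendal} that a separable reflexive module has no reduced cohomology if no non-zero vector is fixed by the {\em FC-centre}, the union of the finite conjugacy classes of $G$. To our knowledge, no infinite finitely generated group was known to have $\ov H^1(G,X)=\{0\}$ for all reflexive modules.

Our main result produces such groups, and covers considerably more than reflexive spaces. Call $(X,\pi)$ {\em tame} if no orbit $\pi(G)x$ contains a sequence equivalent to the unit vector basis of $\ell^1$; the terminology is borrowed from topological dynamics \cite{GM}. Weakly almost periodic modules are tame, and so is every module on a space not containing $\ell^1$. As in \cite{rosendal}, $\Delta G$ and $\A G$ denote the convex and affine hulls of $G$ in the group algebra $\R G$, and $\alpha(\xi)x=\sum_g\xi(g)\alpha(g)x$ for $\xi\in \A G$.

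\begin{thm}\label{main}
Every countable group embeds into a $2$-generated group $G$ such that
$$
\ov H^1(G,X)=\{0\}
$$
for every tame isometric Banach $G$-module $(X,\pi)$. Moreover, there is a single sequence $\xi_n\in \Delta G$ such that
$$
\lim_n\norm{\alpha(g)\alpha(\xi_n)x-\alpha(\xi_n)x}=0
$$
for every affine isometric action $\alpha$ with tame linear part, every $x$ and every $g\in G$.
\end{thm}

By \cite{BG}, the almost fixed points cannot be replaced by fixed points. The class of Banach spaces is also optimal in the following sense.

\begin{cor}\label{ell1}
Let $G$ be an infinite group as in Theorem \ref{main}. A Banach space $X$ contains no isomorphic copy of $\ell^1$ if and only if every uniformly Lipschitz affine action of $G$ on a closed subspace of $X$ almost fixes a point. Also, every affine isometric action of $G$ on a space of non-trivial type fixes a point.
\end{cor}

The elements $\xi_n$ play the part that averages over finite conjugacy classes play in \cite{rosendal}. To make this precise, let $G$ have a finite symmetric generating set $\Sigma$, with word metric $d(g,f)=|g\inv f|$. On the augmentation ideal $\M G=\{\zeta\in \R G\mid \sum_g\zeta(g)=0\}$, consider the Arens--Eells norm
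$$
\norm\zeta_{\sf AE}=\sup\Big\{\sum_g\zeta(g)F(g)\;\Big|\; F\colon G\to \R \text{ is $1$-Lipschitz}\Big\}.
$$

\begin{defi}
A sequence $\xi_n\in \A G$ is {\em coarsely central} if every finite subset of $G$ meets only finitely many of the supports of the $\xi_n$ and $\sup_n\norm{s\xi_n-\xi_n}_{\sf AE}<\infty$ for all $s\in \Sigma$.
\end{defi}

Since $\norm{\xi s-\xi}_{\sf AE}\leqslant 1$ for $\xi\in \Delta G$, the averages over distinct finite conjugacy classes form such a sequence. Recall that a module is {\em mixing} if $\pi(g)x\to 0$ weakly as $g\to \infty$, for every $x$. The theorem from \cite{rosendal} quoted above applies to mixing modules as soon as the FC-centre is infinite. In degree $1$, we can identify the exact hypothesis.

\begin{thm}\label{criterion}
For a finitely generated non-amenable group $G$, the following are equivalent.
\begin{enumerate}
\item $\ov H^1(G,X)=\{0\}$ for every mixing reflexive isometric Banach $G$-module,
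\item $G$ has a coarsely central sequence.
\end{enumerate}
\end{thm}

It follows that neither ${\rm SL}_3(\Z)$ nor Lafforgue's lattices satisfy the conclusion of Theorem \ref{main}, even for reflexive modules (Corollary \ref{lattices}).

The group of Theorem \ref{main} is designed to have a coarsely central sequence. It contains large finite families $(t_v)$ for which left multiplication by a generator has the same effect as permuting the $t_v$ and multiplying them on the right by short words. Additional relations make these families equidistribute in every tame module. Section \ref{sec:tame} contains the one fact about tame modules that we need, and the presentation is given in Section \ref{sec:graphs}. It does not satisfy the usual small cancellation conditions, and Section \ref{sec:pictures} shows that it nevertheless does not collapse. The proof of Theorem \ref{main} is completed in Section \ref{sec:reduced}, and Theorem \ref{criterion} is proved in Section \ref{sec:central}.

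\section{Tame modules and Rademacher averages}\label{sec:tame}

Let $\eps_1,\eps_2,\ldots$ be independent uniformly distributed signs. We use the following theorem of J. Elton \cite{elton}. For every $\delta>0$ there are $c,\beta>0$ such that, if $x_1,\ldots,x_k$ lie in the unit ball of a Banach space and $\E\norm{\sum_i\eps_ix_i}\geqslant \delta k$, then some $J\subseteq \{1,\ldots,k\}$ with $|J|\geqslant ck$ satisfies
\begin{equation}\label{elton}
\NORM{\sum_{i\in J}s_ix_i}\geqslant \beta\sum_{i\in J}|s_i| \qquad\text{for all } s_i\in \R.
\end{equation}
The passage from finite to infinite sets in the next proof is a familiar one in the study of entropy and tameness; compare \cite{KL}.

\begin{lemme}\label{rademacher}
Suppose $(X,\pi)$ is a tame isometric Banach $G$-module, $x\in X$ and $L\subseteq G$ is finite. Then
$$
r_k(x,L)=\max_{u_1,\ldots,u_k\in L}\;\E\,\NORM{\frac 1k\sum_{i=1}^k\eps_i\pi(u_1\cdots u_i)x}
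$$
tends to $0$ as $k\to \infty$.
\end{lemme}

\begin{proof}
Assume that $\norm x=1$ and $r_k(x,L)\geqslant \delta>0$ for infinitely many $k$. For each of these, choose $u_1,\ldots,u_k\in L$ and $J$ so that $|J|\geqslant ck$ and \eqref{elton} holds for $x_i=\pi(u_1\cdots u_i)x$. Let $m$ minimise $h(j)=|J\cap [1,j]|-cj/2$ over $0\leqslant j\leqslant k$. Then
$$
|J\cap (m,m+j]|\geqslant cj/2\qquad\text{for } j\leqslant k-m.
$$
Also $k-m\geqslant h(k)-h(m)\geqslant ck/2$. Discard the first $m$ indices and apply the isometry $\pi(u_1\cdots u_m)\inv$. We obtain arbitrarily long sequences in $L$, each with a set $J$ that satisfies \eqref{elton} and has density at least $c/2$ in every initial segment. As $L$ is finite, a diagonal argument gives an infinite sequence with an infinite set $J$ satisfying \eqref{elton}. This contradicts tameness.
\end{proof}

\section{Labelled graphs and the presentation}\label{sec:graphs}

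Fix a countable group $H$. All paths in graphs are without backtracking.

By \cite{LPS}, there are finite connected $14$-regular graphs $\Theta_n$ whose girths $\gamma_n$ tend to infinity and whose diameters are $O(\gamma_n)$. Passing to a subsequence, assume that $\gamma_1\geqslant 2000$ and $\gamma_{n+1}\geqslant 2\gamma_n$. Let $V_n$ be the vertex set of $\Theta_n$ and $V=\bigsqcup_nV_n$. Note that $\sum_n1/|V_n|<\infty$. By Petersen's $2$-factor theorem, there are permutations $\sigma_1,\ldots,\sigma_7$ of $V$, preserving each $V_n$, such that the edges can be listed without repetition as $(v,i)$, going from $v$ to $\sigma_iv$.

A theorem of D. Osajda \cite[Theorem 1]{osajda} applies to such a sequence. It gives a labelling $\ell$ of the directed edges by a finite set $\Lambda$ with these properties.
\begin{itemize}
\item The labels of an edge and of its reverse determine each other.
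\item Different edges leaving the same vertex have different labels.
\item The label of a path of length at least $\gamma_n/1000$ in $\Theta_n$ is not the label of any other path in $\bigsqcup_m\Theta_m$.
\end{itemize}

Define the {\em colour} of $v\in V$ by
$$
\kappa(v)=\big(\ell(v,1),\ell(v,2),\ell(v,3),\ell(v,4),\ell(\sigma_4v,3)\big)\in \Lambda^5,
$$
and put $\tau_0=\sigma_3$ and $\tau_1=\sigma_4\inv\sigma_3\sigma_4$. All cycles of $\tau_0$ and $\tau_1$ in $V_n$ have length at least $\gamma_n$. We write $\PP_n$ and $\E_n$ for probability and expectation when $v$ is uniformly distributed in $V_n$. Let $a$ and $b$ be two letters and $Y=\{1,a,b\}$, where $1$ is the empty word.

\begin{lemme}\label{random}
There is a map $y\colon V\to Y$ such that, for all $j\in \{0,1\}$, $k\geqslant 1$, $c_i\in \Lambda^5$ and $z_i\in Y$,
$$
\PP_n\big(\kappa(\tau_j^iv)=c_i,\; y(\tau_j^iv)=z_i \text{ for } 0\leqslant i<k\big)-3^{-k}\,\PP_n\big(\kappa(\tau_j^iv)=c_i \text{ for } 0\leqslant i<k\big)
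$$
tends to $0$ as $n\to \infty$.
\end{lemme}

\begin{proof}
Choose the values of $y$ independently and uniformly. When $\gamma_n>k$, the displayed difference has mean $0$. Its first term is an average of $|V_n|$ indicator variables, each of which is independent of all but at most $2k$ of them. Its variance is therefore at most $2k/|V_n|$, which is summable in $n$. So each of the countably many required limits holds almost surely.
\end{proof}

Fix such a map $y$. Let $M=10^4$ and, for $j\geqslant 1$, set
$$
w_j=a^{Mj+1}b\,a^{Mj+2}b\cdots a^{Mj+M}b.
$$
A subword containing $b$ twice occurs in only one place in this family. Hence a subword of $w_j$ that also occurs in another place has length at most $5Mj\leqslant |w_j|/2000$.

Let $S=\{a,b\}\cup \{p_l,q_l\mid l\in \Lambda\}$, where the $p_l$ and $q_l$ are new letters. We now build a directed graph $\Gamma$, some of whose vertices of degree $1$ are {\em marked}. Each edge $e$ has a label $\lambda(e)\in S$ and a second label $\rho(e)$, which is either a letter of $S\sqcup H$ or empty. The label $\rho(e)$ is empty unless specified below.
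\begin{enumerate}
\item Subdivide each edge $(v,i)$ of each $\Theta_n$ into two or three edges. With $l=\ell(v,i)$, their $\lambda$-labels spell $p_lq_l$ if $i\neq 4$ and $p_l\,y(v)\,q_l$ if $i=4$. The first of them has $\rho$-label $a$ if $i=1$ and $b$ if $i=2$.
\item For each $n$, attach a {\em handle}, that is, a path from a new marked vertex to a vertex of $V_n$. Its $\lambda$-label is one of the words $w_j$.
\item For each $x\in S\sqcup H$, add a separate {\em segment}, that is, a path with both ends marked. Its $\lambda$-label is one of the words $w_j$, and its second edge has $\rho$-label $x$.
\end{enumerate}
No word $w_j$ is used twice, and the segments of $a$ and $b$ receive $w_1$ and $w_2$. An edge traversed backwards contributes the inverse of its label.

Introduce a generator $t_v$ for each unmarked vertex $v$ of $\Gamma$, and read $t_v$ as $1$ when $v$ is marked. Let $G$ be generated by $S$, $H$ and the $t_v$, subject to the relations of $H$ and
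\begin{equation}\label{relation}
\rho(e)\,t_{e^+}=t_{e^-}\,\lambda(e)
\end{equation}
for every edge $e$ of $\Gamma$, going from $e^-$ to $e^+$. Multiplying along the subdivided edges, we get, for $v\in V$,
\begin{equation}\label{moves}
\begin{aligned}
a\,t_{\sigma_1v}&=t_v\,p_{\ell(v,1)}q_{\ell(v,1)}, &\qquad t_{\sigma_3v}&=t_v\,p_{\ell(v,3)}q_{\ell(v,3)},\\
b\,t_{\sigma_2v}&=t_v\,p_{\ell(v,2)}q_{\ell(v,2)}, & t_{\sigma_4v}&=t_v\,p_{\ell(v,4)}\,y(v)\,q_{\ell(v,4)}.
\end{aligned}
\end{equation}

\begin{lemme}\label{generation}
The group $G$ is generated by $a$ and $b$ and has no non-zero homomorphism to $\R$.
\end{lemme}

\begin{proof}
The segment of $x\in S\sqcup H$ gives a relation $x=w_j$. Every vertex $v$ is connected to a marked vertex, so \eqref{relation} shows that $t_v\in \langle a,b\rangle$ too. Let $A_1<A_2$ be the exponent sums of $a$ in $w_1$ and $w_2$. The relations $a=w_1$ and $b=w_2$ impose on the values of a homomorphism at $a$ and $b$ a homogeneous linear system with determinant $(A_1-1)(M-1)-MA_2\neq 0$.
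\end{proof}

A {\em circuit} in $\Gamma$ is a non-trivial path that either has marked endpoints or is cyclic, with no backtracking as a cyclic path. A subpath $P$ of a circuit is a {\em piece} if there is a path $P'$ in $\Gamma$ with the same $\lambda$-label such that, for every $i$, the $i$th edges of $P$ and $P'$ are different.

\begin{lemme}\label{pieces}
The $\lambda$-label of every path in $\Gamma$ is a reduced word. If $C$ is a circuit, at most half of its edges, counted with multiplicity, have a non-empty $\rho$-label, and every piece of $C$ has length at most $|C|/200$.
\end{lemme}

\begin{proof}
Different edges leaving a vertex of $\Gamma$ read different letters of $S^{\pm1}$, which gives the first statement. The second holds since $C$ consists of complete subdivided edges, handles and segments, each of which has length at least $2$ and at most one $\rho$-label.

Let $P$ be a piece of $C$, with $P'$ as in the definition. A path labelled by $a^{\pm 1}$ and $b^{\pm 1}$ only is either a single edge or lies in one handle or segment. So a portion of $P$ within a handle or segment labelled $w_j$ has length at most $|w_j|/2000$. This settles the case where $C$ is a segment.

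Otherwise, $C$ consists of a closed path in a subdivided $\Theta_n$, of length at least $2\gamma_n$, possibly preceded and followed by the handle. The portions of $P$ in the handle have total length at most $|C|/2000$. Suppose the remaining portion runs over $k$ complete edges of $\Theta_n$. The letters $p_l$ and $q_l$ force $P'$ to run over a different path of $k$ complete edges in some $\Theta_m$, with the same $\ell$-label. Thus $k<\gamma_n/1000$, and this portion has length at most $3k+4\leqslant \gamma_n/200\leqslant |C|/400$.
\end{proof}

Nothing similar is true of $\rho$. Every word in $a$ and $b$ can be read as a $\rho$-label from every vertex of $V$, and all that we shall use about these labels is that they are short.

\section{Pictures and small cancellation}\label{sec:pictures}

We work with pictures, the duals of van Kampen diagrams; see \cite{pride} or \cite[Chapter V]{LS}. A {\em picture} consists of finitely many disjoint closed discs in the sphere and disjoint arcs outside them with endpoints on their boundaries. Each arc is transversely oriented and labelled by a generator, so that a cyclic word is read around each disc. By van Kampen's lemma, a word is trivial in $G$ if and only if it is read around one disc of a picture in which all other discs read relators or their inverses. If two discs for the same relator are joined by an arc representing the same position of that relator at both ends, then they are mirror images and can be cancelled.

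\begin{prop}\label{embedding}
The natural homomorphism $H\to G$ is injective.
\end{prop}

\begin{proof}
Suppose $h\in H\setminus\{1\}$ is trivial in $G$. Call a disc for one of the relations \eqref{relation} a {\em cell}, and take a picture for $h$ with the least number of cells. There is at least one cell, and no two cells can be cancelled. Erase all other discs and all arcs labelled by elements of $H$. We show that what remains cannot exist.

\medskip
\noindent{\em Step 1: Bands and faces.}
The cell of an edge $e$ reads $\rho(e)t_{e^+}\lambda(e)\inv t_{e^-}\inv$ or its inverse. It thus carries one {\em $\lambda$-end} of an arc, at most one {\em $\rho$-end}, and an end of a $t$-arc for each unmarked endpoint of $e$. The $t$-arcs link the cells into {\em bands}, which are chains or rings. Consecutive cells of a band belong to different edges, since otherwise they would cancel. So every band traces a circuit in $\Gamma$. The transverse orientations of the $t$-arcs point towards the side of each cell that carries its $\lambda$-end. Hence all $\lambda$-ends lie on one side of the band, where they spell the $\lambda$-label of the circuit, and all $\rho$-ends lie on the other.

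The rings cut the sphere into regions whose adjacency graph is a tree. Direct each edge of this tree towards the $\lambda$-side of its ring and choose a sink. Replace each ring bordering the chosen region, together with everything beyond it, by a disc. Thicken each chain in the region to a disc. We call the resulting discs {\em faces}; there is at least one.

The boundary of a face $f$ consists of a {\em $\lambda$-part} and, if $f$ comes from a chain, a complementary interval, its {\em $\rho$-part}. Let $|f|$ be the number of its $\lambda$-ends. By Lemma \ref{pieces}, $f$ has at most $|f|/2$ $\rho$-ends. Call an arc {\em proper} if both its ends are $\lambda$-ends. A {\em ribbon} is a family of parallel proper arcs that are consecutive at both ends. A proper arc joins the cells of two different edges of $\Gamma$, so a ribbon meets a face along a piece. By Lemma \ref{pieces},
\begin{equation}\label{ribbon}
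\text{a ribbon meeting the face $f$ contains at most $|f|/200$ arcs.}
\end{equation}

\medskip
\noindent{\em Step 2: A minimal pocket.}
A {\em pocket} is an open disc in the sphere bounded by one or two proper arcs, alternating with as many intervals from the $\lambda$-parts of faces outside it. Call a pocket {\em empty} if it contains no face. In the closure of an empty pocket, no arc joins one of these intervals to itself, since an innermost such arc would exhibit an unreduced $\lambda$-label. Therefore an empty pocket is bounded by two arcs, and these form a ribbon together with the arcs between them.

Let $U$ be a non-empty pocket containing as few faces as possible. If all pockets are empty, let $U$ be the whole sphere. Denote by $\mathcal F$ the set of faces in $U$. In either case,
\begin{equation}\label{minimal}
\text{a pocket that is contained in $U$ and misses some face of $\mathcal F$ is empty.}
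\end{equation}

We claim that the proper arcs from a face $f\in \mathcal F$ to any other face $f'$ form at most four ribbons. We may assume that there are at least two such arcs. They cut the complement of $f\cup f'$ into regions, each lying between two cyclically consecutive arcs. At most two regions border a $\rho$-part of $f$ or $f'$. The complement of $U\cup f'$ has at most two components and avoids $f$ and the arcs, so at most two regions fail to lie in $U$. All other regions are pockets, which are empty by \eqref{minimal}. The claim follows.

Similarly, the proper arcs from $f\in \mathcal F$ to itself form at most one ribbon. Indeed, they cut the complement of $f$ into regions whose adjacency graph is a tree. At most one region borders the $\rho$-part of $f$, and at most one meets the connected complement of $U$. No other region is a leaf of the tree, since it would be an empty pocket bounded by a single arc. So the tree is a path whose interior vertices are empty pockets.

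\medskip
\noindent{\em Step 3: Counting.}
Join two distinct faces of $\mathcal F$ when there is a proper arc between them. This defines a simple planar graph. By repeatedly removing a vertex of degree at most $5$, we can orient it with all out-degrees at most $5$. Charge to $f\in \mathcal F$ its proper arcs to its out-neighbours, to the at most two faces bounding $U$, and to itself. These make up at most $7\cdot 4+1=29$ ribbons, and every proper arc with an end on a face of $\mathcal F$ is charged.

Let $N=\sum_{f\in \mathcal F}|f|>0$. By \eqref{ribbon}, at most $2\cdot 29N/200$ of the $\lambda$-ends on faces of $\mathcal F$ belong to proper arcs. Each of the others is joined to a $\rho$-end, which must lie on a face of $\mathcal F$, since the boundary of $U$ contains no $\rho$-end. Hence
$$
N\leqslant \frac{58}{200}N+\frac 12N,
$$
a contradiction.
\end{proof}

\section{Reduced cohomology}\label{sec:reduced}

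Let $(X,\pi)$ be a tame isometric Banach module for the group $G$ of Section \ref{sec:graphs}. For $j\in\{0,1\}$, a colour $c\in \Lambda^5$ and $z\in Y$, consider the contractions
$$
P^j_{n,c}=\E_n\big[\mathbf 1_{\kappa(v)=c}\;\pi(t_{\sigma_4^jv})\big],\qquad
P^j_{n,c,z}=\E_n\big[\mathbf 1_{\kappa(v)=c}\,\mathbf 1_{y(v)=z}\;\pi(t_{\sigma_4^jv})\big].
$$
The first lemma says that a tame module cannot detect the letter $y(v)$ from either end of the edge $(v,4)$.

\begin{lemme}\label{blind}
For all $j$, $c$ and $z$, we have $P^j_{n,c,z}-\frac 13P^j_{n,c}\to 0$ in the strong operator topology.
\end{lemme}

\begin{proof}
Write $\tau=\tau_j$, $g_v=t_{\sigma_4^jv}$ and $\eta(v)=\mathbf 1_{y(v)=z}-\frac 13$. By \eqref{moves},
$$
g_{\tau v}=g_v\,u(v),\qquad\text{where } u(v)=p_lq_l \text{ and } l=\ell(\sigma_4^jv,3).
$$
Thus $u(v)$ is determined by $\kappa(v)$ and lies in the finite set $L=\{1\}\cup\{p_lq_l\mid l\in \Lambda\}$. Fix $x\in X$ and $k\geqslant 1$. As $\tau$ permutes $V_n$, we may replace $v$ by $\tau^iv$ and average over $0\leqslant i<k$. Taking out the isometry $\pi(g_v)$, we find that
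$$
\NORM{P^j_{n,c,z}x-\tfrac 13P^j_{n,c}x}\leqslant
\E_n\NORM{\frac 1k\sum_{i=0}^{k-1}\mathbf 1_{\kappa(\tau^iv)=c}\;\eta(\tau^iv)\,\pi\big(u(v)u(\tau v)\cdots u(\tau^{i-1}v)\big)x}.
$$
The norm on the right depends only on the values of $\kappa$ and $y$ at $v,\tau v,\ldots,\tau^{k-1}v$. By Lemma \ref{random}, up to an error tending to $0$ as $n\to\infty$, we may replace the $\eta(\tau^iv)$ by independent variables of mean $0$, bounded by $1$ and independent of the colours. Condition on the colours. Symmetrisation and the contraction principle for Rademacher sums then bound the expectation by $2r_k(x,L)$. Since $k$ is arbitrary, Lemma \ref{rademacher} finishes the proof.
\end{proof}

Let $X_0$ be the closed linear span of the vectors $\pi(g)x-x$. This is an invariant subspace, and $G$ acts trivially on $X/X_0$. Because $a-1$ and $b-1$ generate $\M G$ as a right ideal, $X_0$ is also the closed span of the ranges of $\pi(a)-I$ and $\pi(b)-I$.

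\begin{lemme}\label{equidistribution}
For every colour $c$ and every $x\in X_0$, we have $\lim_n\norm{P^0_{n,c}x}=0$.
\end{lemme}

\begin{proof}
Let $l$ be the fourth coordinate of $c$. By \eqref{moves}, $P^1_{n,c,z}=P^0_{n,c,z}\,\pi(p_lzq_l)$. So Lemma \ref{blind} gives
$$
P^0_{n,c}\,\pi(p_lzq_l)-P^1_{n,c}\longrightarrow 0
$$
strongly, for each $z\in \{1,a,b\}$. Subtracting the case $z=1$ from the other two, we see that $P^0_{n,c}\,\pi(p_l)\big(\pi(z)-I\big)\to 0$ strongly for $z=a,b$. The contractions $P^0_{n,c}$ therefore tend to $0$ pointwise on $\pi(p_l)X_0=X_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generation} and Proposition \ref{embedding}, $G$ is generated by $a,b$ and contains $H$. Put
$$
\xi_n=\frac 1{|V_n|}\sum_{v\in V_n}t_v\in \Delta G.
$$
Let $\alpha$ be an affine isometric action with tame linear part $\pi$, and fix $x\in X$. The map $\phi(g)=\alpha(g)x-x$ is a cocycle, so it induces a homomorphism $G\to X/X_0$. This is zero by Lemma \ref{generation}, whence $\phi(G)\subseteq X_0$.

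For a colour $c$ with first coordinate $l$, let $u_c=p_lq_l$. By \eqref{moves}, $a\,t_{\sigma_1v}=t_v\,u_{\kappa(v)}$. Consequently,
\begin{align*}
\alpha(a)\alpha(\xi_n)x-\alpha(\xi_n)x
&=\E_n\big[\alpha(a\,t_{\sigma_1v})x-\alpha(t_v)x\big]\\
&=\E_n\big[\pi(t_v)\phi(u_{\kappa(v)})\big]
=\sum_{c\in \Lambda^5}P^0_{n,c}\,\phi(u_c).
\end{align*}
This tends to $0$ in norm by Lemma \ref{equidistribution}. The same computation with $\sigma_2$ applies to $b$, and the conclusion for all $g\in \langle a,b\rangle$ follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ell1}]
By the rescaling argument of Gromov and Schoen (see \cite{stalder}), an affine isometric action of a finitely generated group without a fixed point gives rise to one without almost fixed points on an ultrapower of the space. An ultrapower of a space of non-trivial type does not contain $\ell^1$. So the last assertion follows from Theorem \ref{main}. In particular, $G$ has property (T) and, being infinite, is not amenable.

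A uniformly Lipschitz affine action with linear part $\pi$ is isometric for the equivalent norm $\sup_g\norm{\pi(g)\,\cdot\,}$. This gives one implication of the first assertion. For the other, let $G$ act by translation on the hyperplane $\{\zeta\in \ell^1(G)\mid \sum_g\zeta(g)=1\}$, which is affinely isomorphic to $\ell^1$. By Reiter's criterion, non-amenability provides a constant $K$ such that, for a fixed finite generating set $\Sigma$,
\begin{equation}\label{reiter}
\norm\zeta_1\leqslant K\sum_{s\in \Sigma}\norm{s\zeta-\zeta}_1\qquad\text{for all }\zeta\in \ell^1(G).
\end{equation}
So this action does not almost fix a point.
\end{proof}

Our presentation is infinite, and we do not know whether an infinite finitely presented group can satisfy the conclusion of Theorem \ref{main}.

\section{Coarsely central sequences}\label{sec:central}

In this section, $G$ is any non-amenable group with a finite symmetric generating set $\Sigma$, so that \eqref{reiter} holds. Functions $F$ on $G$ are extended linearly to $\R G$. We call $F$ {\em slow} if $F(gs)-F(g)\to 0$ as $g\to \infty$, for each $s\in \Sigma$. Slow functions may be unbounded.

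\begin{lemme}\label{slow}
If $(\xi_n)$ is coarsely central and $F\colon G\to \R$ is slow, then $F(s\xi_n-\xi_n)\to 0$ for all $s\in \Sigma$.
\end{lemme}

\begin{proof}
Fix $\eps>0$. As $F$ varies by more than $\eps$ along only finitely many edges of the Cayley graph, there is a constant $C$ with $|F(g)-F(f)|\leqslant \eps\, d(g,f)+C$ for all $g,f$. The constant is not needed if a geodesic from $g$ to $f$ avoids these edges. If it does not, and $g,f$ lie outside a sufficiently large ball, then $C\leqslant \eps\, d(g,f)$. So $F$ agrees outside a ball with a $2\eps$-Lipschitz function on $G$. Hence $|F(s\xi_n-\xi_n)|\leqslant 2\eps\norm{s\xi_n-\xi_n}_{\sf AE}$ for all large $n$.
\end{proof}

For a family $F=(F_s)_{s\in \Sigma}$ of real functions on $G$, define its {\em divergence} by
$$
DF(g)=\sum_{s\in \Sigma}\big(F_s(sg)-F_s(g)\big).
$$
Bounded solutions of $DF=1$ witness non-amenability, as in the work of J. Block and S. Weinberger \cite{BW}. Here we need slow ones.

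\begin{lemme}\label{ponzi}
If $G$ has no coarsely central sequence, there is a family $F$ of slow functions with $DF=1$.
\end{lemme}

\begin{proof}
For each $k\geqslant 1$, there is a radius $R_k\geqslant 1$ such that $\sum_s\norm{s\xi-\xi}_{\sf AE}\geqslant k$ for all $\xi\in \A G$ supported on $\{g\mid |g|\geqslant R_k\}$. We may assume that $R_{k+1}\geqslant 4R_k$. By homogeneity,
$$
\Big|\sum_g\xi(g)\Big|\leqslant \frac 1k\sum_{s\in \Sigma}\norm{s\xi-\xi}_{\sf AE}
$$
for all $\xi\in \R G$ supported there. The functionals on $(\M G,\norm\cdot_{\sf AE})$ are given by Lipschitz functions. So the Hahn--Banach theorem provides a family $F^k$ of $\frac 1k$-Lipschitz functions, vanishing at the identity, with $DF^k(g)=1$ whenever $|g|\geqslant R_k$.

Let $\theta_k(g)=\min\{1,\max\{0,|g|/R_k-1\}\}$ and
$$
F=F^1+\sum_{k\geqslant 2}\theta_k\cdot(F^k-F^{k-1}).
$$
Thus $F=(1-\theta_k)F^{k-1}+\theta_kF^k$ on the annulus $R_k\leqslant |g|\leqslant R_{k+1}$. Multiplying $g$ by a generator on either side changes $\theta_k(g)$ by at most $1/R_k$. It does so only when $|g|\leqslant 2R_k+1$, where $F^{k-1}$ and $F^k$ are $O(R_k/k)$. It follows that both $F(gs)-F(g)$ and $DF(g)-1$ are $O(1/k)$ on that annulus. So $F$ is slow and $1-DF\in c_0(G)$.

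Finally, the operator $D\colon c_0(G)^\Sigma\to c_0(G)$ is surjective, since its adjoint is bounded below by \eqref{reiter}. We can therefore correct $F$ by an element of $c_0(G)^\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
(2)$\Rightarrow$(1): Let $\alpha$ be an affine isometric action on $X$ with mixing linear part $\pi$ and cocycle $\phi$, and put $x_n=\alpha(\xi_n)0$. For $x^*\in X^*$, the function $F=x^*\circ \phi$ is slow, because $F(gs)-F(g)=x^*(\pi(g)\phi(s))$. By Lemma \ref{slow},
$$
x^*\big(\alpha(s)x_n-x_n\big)=F(s\xi_n-\xi_n)\longrightarrow 0.
$$
Thus $(\alpha(s)x_n-x_n)_{s\in \Sigma}$ is weakly null in $X^\Sigma$. By Mazur's theorem, suitable convex combinations of the $x_n$ are almost fixed.

(1)$\Rightarrow$(2): Suppose (2) fails and take $F$ from Lemma \ref{ponzi}. Let $Z$ be the kernel of $D$ in $c_0(G)^\Sigma$. The right translations $\pi(g)z=z(\,\cdot\, g)$ commute with $D$. So $(Z,\pi)$ is an isometric module, and $\phi(g)=F(\,\cdot\, g)-F$ is a cocycle with values in $Z$. The associated affine action $\alpha$ does not almost fix a point, since
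$$
\sum_{s\in \Sigma}\big(\alpha(s)z-z\big)_s(1)=D(F+z)(1)=1\qquad\text{for all } z\in Z.
$$

To pass to a reflexive space, let $W$ be the closed absolutely convex hull of $\pi(G)\phi(\Sigma)$. It is weakly compact, as $Z$ is mixing. Let $\norm\cdot_m$ be the Minkowski functional of $2^mW+2^{-m}B_Z$, where $B_Z$ is the unit ball. By the theorem of Davis, Figiel, Johnson and Pe\l czy\'nski \cite{DFJP},
$$
X=\Big\{z\in Z\;\Big|\; \norm z_X^2=\sum_{m\geqslant 1}\norm z_m^2<\infty\Big\}
$$
is a reflexive Banach space that contains $W$ and is continuously included in $Z$. Its norm is $\pi$-invariant and $\phi(G)\subseteq X$. So $\alpha$ restricts to an affine isometric action on $X$, again without almost fixed points. The weak topologies of $X$ and $Z$ agree on the weakly compact balls of $X$, so $X$ is mixing. Hence (1) fails.
\end{proof}

We end by separating Theorem \ref{main} from the rigidity of lattices. The use of the boundary below is modelled on the proper proximality of R. Boutonnet, A. Ioana and J. Peterson \cite{BIP}.

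\begin{cor}\label{lattices}
Suppose a finitely generated non-amenable group $G$ acts properly by isometries on a proper ${\rm CAT}(0)$ space $\Omega$ and preserves no probability measure on the visual boundary $\partial \Omega$. Then $G$ has an affine isometric action without almost fixed points on a reflexive Banach space. This applies to all lattices in ${\rm SL}_m(\R)$ and ${\rm SL}_m(\Q_p)$ with $m\geqslant 3$.
\end{cor}

\begin{proof}
Otherwise, Theorem \ref{criterion} gives a coarsely central sequence $(\xi_n)$. As $\norm\cdot_1\leqslant 2\norm\cdot_{\sf AE}$ on $\M G$, it is bounded in $\ell^1(G)$ by \eqref{reiter}. Fix $o\in \Omega$ and push the $\xi_n$ forward by $g\mapsto go$. A subsequence converges weak$^*$ on $\Omega\cup\partial \Omega$ to a signed measure $\mu$ of total mass $1$, carried by $\partial \Omega$. For every continuous function $f$ on $\Omega\cup\partial \Omega$, the function $g\mapsto f(go)$ is slow. By Lemma \ref{slow}, $\mu$ is $G$-invariant. Then so is its normalised total variation, a contradiction.

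For a lattice, let $\Omega$ be the symmetric space or the building. Averaging a lattice-invariant probability measure on $\partial\Omega$ over the finite volume quotient would give one that is invariant under the ambient group. There is no such measure, since the orbits of the ambient group in $\partial \Omega$ are non-trivial flag varieties.
\end{proof}

\end{document}
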